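# Scattering for the energy-critical fourth-order Schrödinger equation without radial symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove global well-posedness and scattering in $\dot H^2(\mathbb R^d)$ for the energy-critical fourth-order Schrödinger equation in every dimension $d\ge5$. The result covers all data in the defocusing case and all data below the ground state in the focusing case. For non-radial data it was previously known only in the defocusing case with $d\ge 8$. The proof uses a Morawetz identity with a fixed centre, where the centre and the radius are selected from the time-integrated energy density.

## 1. Introduction

Let $d\ge5$, $p=\frac8{d-4}$ and $\mu\in\{1,-1\}$. We study
$$
i\partial_tu+\Delta^2u+F(u)=0,\qquad F(u)=\mu|u|^pu,\qquad u(0)=u_0\in\dot H^2(\mathbb R^d).\tag{1.1}
$$
The conserved energy is
$$
E(f)=\tfrac12\|\Delta f\|_2^2+\mu\tfrac{d-4}{2d}N(f),\qquad N(f)=\int|f|^{p+2}\,dx .
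$$
It is invariant under the group $\Gamma$ of maps
$$g_{y,\lambda}f(x)=\lambda^{-\frac{d-4}2}f\big((x-y)/\lambda\big).$$
This group also acts on solutions, with time rescaled by $\lambda^4$. In the focusing case $\mu=-1$ there is a stationary solution, the ground state $W=c_d(1+|x|^2)^{-(d-4)/2}$. Define $\Omega$ and $E^*$ as follows.

- If $\mu=1$, let $\Omega=\dot H^2$ and $E^*=\infty$.
- If $\mu=-1$, let $\Omega=\{f:\ E(f)<E(W),\ \|\Delta f\|_2<\|\Delta W\|_2\}$ and $E^*=E(W)$.

**Theorem 1.** *Let $d\ge5$, $\mu=\pm1$, $u_0\in\Omega$ and $E(u_0)\le E_0<E^*$. Then the solution of (1.1) is global, and*
$$\|u\|_{L^{2(d+4)/(d-4)}(\mathbb R\times\mathbb R^d)}\le C(d,E_0).$$
*Moreover there are $u_\pm\in\dot H^2$ such that $\|u(t)-e^{it\Delta^2}u_\pm\|_{\dot H^2}\to0$ as $t\to\pm\infty$.*

The focusing threshold is sharp, since $W$ does not scatter.

### Previous results and what is new

In the defocusing case, Pausader [17] proved the theorem for radial data. The radial assumption was removed by Pausader [18] for $d=8$, and by Miao, Xu and Zhao [15] for $d\ge9$.

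In the focusing case, Miao, Xu and Zhao [14] and Pausader [19] proved it for radial data. The authors of [14] point out that, for lack of Galilean invariance, the radial assumption seems difficult to remove even in high dimensions. Inui, Komada and Nishimura [8] recently removed it for the energy-subcritical powers $\frac8{d-1}\le p<\frac8{d-4}$ and $H^2$ data. Their proof uses the conserved momentum, which is not defined on $\dot H^2$.

For the second-order equation, the corresponding focusing theorem is due to Kenig and Merle [9] for radial data. The general case is due to Killip and Visan [10], Dodson [5], and Su and Zhao [22].

**The new cases of Theorem 1 are the non-radial defocusing problem for $d=5,6,7$ and the non-radial focusing problem for every $d\ge5$.** A stronger focusing statement, assuming only $\sup_t\|\Delta u(t)\|_2<\|\Delta W\|_2$, is conjectured in [14] and proved there for radial solutions. We do not prove that version.

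### The rigidity theorem

Define an energy density and a symmetric stress tensor by
$$
e[f]=|\nabla^2f|^2+|f|^{p+2},\qquad
T[f]_{kl}=\operatorname{Re}\big(\Delta\bar f\,\partial_k\partial_lf\big)+\frac\mu d|f|^{p+2}\delta_{kl}.
$$
Then $|T[f]|\le Ce[f]$ pointwise. Write $M:M'=\sum M_{kl}M'_{kl}$. Throughout, **$\Pi$ denotes an orthogonal projection of $\mathbb R^d$ of rank $d-4$.**

Let $\mathcal K\subset\dot H^2$ be compact. A *$\mathcal K$-solution* is a maximal solution with $u(t)\in g_{x(t),\lambda(t)}\mathcal K$ throughout its lifespan, for some measurable functions $x(t)$ and $\lambda(t)$.

**Theorem 2.** *Let $\mathcal K\subset\dot H^2$ be compact, and suppose that $\int\Pi:T[f]\,dx>0$ for all $f\in\mathcal K$ and all $\Pi$. Then there is no $\mathcal K$-solution.*

### Method

We use a one-particle Morawetz identity, as do Miao, Zhang and Zheng [16] for the wave–Hartree equation. They exclude compact solutions by a Morawetz identity with a *fixed centre*, whose nonlinear term has a sign only after integration. They compare it with a lower bound on the time-integrated potential energy of the concentrated core. A causality property keeps the core close enough to the centre.

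Equation (1.1) has no causality property, and its Morawetz functional is unbounded on $\dot H^2$. Our argument differs from theirs in three ways.

1. We do not control $x(t)$. Instead we choose the centre to be a typical point of the measure $\int e[u(t)]\,dt$, and the radius by a stopping rule.
2. We apply the Morawetz identity to $u$ minus a time-dependent affine function. All errors are then controlled by the local energy, so no additional decay of $u$ is needed.
3. We use all Morawetz vector fields at once. In a limit, the time-integrated stress becomes a divergence-free measure with constant matrix direction and growth at most $R^{9/2}$. Positivity of the integrated stress makes this matrix have rank at least five, which forces growth at least $R^5$.

The third step borrows from the theory of divergence-free matrix measures [1, 4, 21]. Heat-flow smoothing of such measures is also used by Gennaioli and Rindler [6]. Virial identities in a proper subspace were used by Pausader [20], and a codimension-one analogue of Lemma 4 for subcritical powers is in [8].

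We write $B_R=B(0,R)$ and identify locally integrable functions with measures.

## 2. Local theory

Put $U(t)=e^{it\Delta^2}$ and $D_{t_0}h(t)=i\int_{t_0}^tU(t-s)h(s)\,ds$. A *solution* on $I$ is a function $u\in C(I;\dot H^2)$ that lies in $L^{2(p+1)}_{t,x}$ on compact subintervals and satisfies $u=U(t-t_0)u(t_0)+D_{t_0}F(u)$. Note that $2(p+1)=\frac{2(d+4)}{d-4}$.

We use the following results from [17]; see also [14, §1] and [18, §3].

**Strichartz estimate.** For $t_0\in J$,
$$
\|u\|_{S(J)}:=\|\Delta u\|_{L^\infty_tL^2_x}+\|\Delta u\|_{L^2_tL_x^{\frac{2d}{d-4}}}
\lesssim\|u(t_0)\|_{\dot H^2}+\|\nabla(i\partial_t+\Delta^2)u\|_{L^2_tL_x^{\frac{2d}{d+2}}}.\tag{2.1}
$$

**Cauchy problem.** Each datum in $\dot H^2$ has a unique maximal solution, on an open interval $I$. It conserves energy and has finite $S$-norm on compact subintervals. If its $L^{2(p+1)}_{t,x}$-norm on $[t_0,\sup I)$ is finite, then $\sup I=\infty$ and it scatters forward. Each $\phi\in\dot H^2$ is the forward scattering state of a solution with finite $S$-norm near $+\infty$. The same statements hold backward in time.

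By interpolation and Sobolev embedding,
$$
\|\nabla^ku\|_{L^a_tL^b_x}\lesssim\|u\|_S\quad\text{if } k\in\{0,1\},\ \ 2\le a\le\infty,\ \ b<\infty,\ \ \tfrac4a+\tfrac db=\tfrac{d-4}2+k.\tag{2.2}
$$

It is convenient to have a perturbation theory without derivatives. Set
$$
q=\frac{8d}{d-4},\qquad \ell=\frac{2d^2}{(d-1)(d-4)},\qquad \ell_1=\frac{2d^2}{(d-2)(d-4)},
$$
$$
X=L^q_tL^\ell_x,\qquad Y=L_t^{q/(p+1)}L_x^{\ell/(p+1)} .
$$
Both spaces are reflexive. We have $\|u\|_X\lesssim\|u\|_S$ by (2.2), and
$$\|F(u)-F(v)\|_Y\lesssim(\|u\|_X^p+\|v\|_X^p)\|u-v\|_X.$$

**Lemma 3.**

(a) *$\|D_{t_0}h\|_X\lesssim\|h\|_Y$, uniformly in $t_0\in[-\infty,\infty]$.*

(b) *If $u$ is a solution with $\|u\|_{X(J)}\le M$ and $t_0\in J$, then $\|u\|_{S(J)}\le C(M)\|u(t_0)\|_{\dot H^2}$.*

(c) *Let $t_n\in J_n$ and $f_n\in\dot H^2$. Suppose that $\|\tilde u_n\|_{X(J_n)}$ is bounded and*
$$\|\tilde u_n-U(t-t_n)f_n-D_{t_n}F(\tilde u_n)\|_{X(J_n)}\to0.$$
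*Then for large $n$ the solution with $u_n(t_n)=f_n$ exists on the interval $J_n$, and $\|u_n-\tilde u_n\|_{X(J_n)}\to0$.*

*Proof.* (a) By Ben-Artzi, Koch and Saut [2], the convolution kernel of $U(1)$ is $O((1+|x|)^{-d/3})$. So $U(1)$ maps $L^1\to L^s$ and $L^{s'}\to L^\infty$ for every $s>3$. Interpolating with the $L^2$ bound, it maps $L^a\to L^b$ whenever
$$\tfrac1a=\tfrac12+\alpha,\qquad \tfrac1b=\tfrac12-\gamma,\qquad 0<\alpha,\gamma<\tfrac12,\qquad \tfrac13<\gamma/\alpha<3 .$$
For $(a,b)=(\ell/(p+1),\ell)$ we have $\alpha=\frac{3d-4}{2d^2}$ and $\gamma=\frac{5d-4}{2d^2}$, which satisfy these conditions. By scaling, $\|U(t)\|_{L^a\to L^b}\lesssim|t|^{-1+1/d}$. Since $p/q=1/d$, the Hardy–Littlewood–Sobolev inequality in time gives (a).

(b) By Hölder's inequality and (2.2),
$$\|\nabla F(u)\|_{L^2_tL_x^{2d/(d+2)}}\lesssim\|u\|_X^p\|\nabla u\|_{L_t^{2d/(d-2)}L_x^{\ell_1}}\lesssim\|u\|_X^p\|u\|_S.$$
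Split $J$ into intervals of small $X$-norm and apply (2.1).

(c) Split $J_n\cap[t_n,\infty)$ into boundedly many consecutive intervals on which $\|\tilde u_n\|_X\le\eta$. For $\tau$ in the lifespan of $u_n$, let $z_k$ be the $X$-norm of $u_n-\tilde u_n$ on the part of the $k$-th interval before $\tau$. By (a),
$$z_k\le o(1)+C\sum_{l\le k}(\eta^p+z_l^p)z_l .$$
Take $C\eta^p\le\frac14$. Induction on $k$ and continuity in $\tau$ give $z_k=o(1)$, uniformly in $\tau$. By (b) and the continuation criterion, $u_n$ exists on $J_n\cap[t_n,\infty)$. The other time direction is the same. ∎

## 3. Positivity of the integrated stress

Let $\Sigma=\|\Delta W\|_2^2=N(W)$, so that $E(W)=\frac2d\Sigma$ when $\mu=-1$. The sharp Sobolev inequality [11] reads
$$N(f)/\Sigma\le\big(\|\Delta f\|_2^2/\Sigma\big)^{\frac d{d-4}}.\tag{3.1}$$
In particular $N(f)\le\|\Delta f\|_2^2$ when $\|\Delta f\|_2^2\le\Sigma$. Hence
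$$E(f)\ge\tfrac2d\|\Delta f\|_2^2\qquad\text{if }\mu=1,\text{ or if }\mu=-1\text{ and }\|\Delta f\|_2^2\le\Sigma.\tag{3.2}$$
It follows that $\Omega$ is invariant under the flow, and that $\{f\in\Omega:E(f)\le E_0\}$ is closed and bounded for $E_0<E^*$.

**Lemma 4.** *If $f\in\Omega\setminus\{0\}$, then $\int\Pi:T[f]\,dx>0$ for every $\Pi$.*

*Proof.* After a rotation, $x=(y,z)\in\mathbb R^4\times\mathbb R^{d-4}$ and $\Pi$ projects onto the second factor. Write $\xi=(\eta,\zeta)$ and
$$K_1(f)=\int|\xi|^2|\eta|^2|\hat f|^2,\qquad K_2(f)=\int|\xi|^2|\zeta|^2|\hat f|^2 .$$
Both are positive. By Plancherel's theorem,
$$\int\Pi:T[f]\,dx=K_2+\mu\tfrac{d-4}dN(f).$$
This settles the case $\mu=1$.

Let $\mu=-1$, and put $f_\theta(y,z)=f(\theta y,z)$. Since $(\theta^2|\eta|^2+|\zeta|^2)^2\le(\theta^4|\eta|^2+|\zeta|^2)|\xi|^2$,
$$\|\Delta f_\theta\|_2^2\le K_1+\theta^{-4}K_2,\qquad N(f_\theta)=\theta^{-4}N(f).$$
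Choose $\theta^{-4}=\frac{(d-4)K_1}{4K_2}$, so that $\|\Delta f_\theta\|_2^2\le\frac d4K_1$. Applying (3.1) to $f_\theta$ gives
$$\frac{d-4}dN(f)\le K_2(f)\Big(\frac{K_1(f)}{2E(W)}\Big)^{\frac4{d-4}}.\tag{3.3}$$
This holds for every nonzero $f\in\dot H^2$.

It remains to show that $K_1(f)<2E(W)$ for $f\in\Omega$. Otherwise $K_1(sf)=2E(W)$ for some $s\in(0,1]$. Then (3.3) gives
$$2E(sf)=K_1(sf)+K_2(sf)-\tfrac{d-4}dN(sf)\ge2E(W).$$
But $N(f)\le\|\Delta f\|_2^2$, so $s\mapsto E(sf)$ is nondecreasing on $[0,1]$. Thus $E(f)\ge E(W)$, a contradiction. ∎

## 4. Reduction to a compact solution

This step follows Kenig and Merle [9]; compare [14, 18]. We give a proof that covers both signs and all dimensions.

We use two facts about $\Gamma$. First, if $g_n$ leaves every compact subset of $\Gamma$, then $g_nf\rightharpoonup0$ in $\dot H^2$. Second, suppose that $f_n$ is bounded in $\dot H^2$ and does not tend to $0$ in $L^{p+2}$. Then, along a subsequence, $g_nf_n$ has a nonzero weak limit for suitable $g_n\in\Gamma$ (Gérard [7]).

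**Proposition 5.** *If Theorem 1 fails, there is a $\mathcal K$-solution for some compact $\mathcal K\subset\Omega\setminus\{0\}$.*

*Proof.* For $E_0<E^*$, let $\Lambda(E_0)$ be the supremum of the $X$-norms of maximal solutions in $\Omega$ with energy at most $E_0$. By Lemma 3(b), Theorem 1 holds if $\Lambda$ is always finite. By Lemma 3(c) with $\tilde u_n=0$, it is finite for small $E_0$. So we may assume
$$0<E_c:=\sup\{E_0:\Lambda(E_0)<\infty\}<E^* .$$

**Claim.** *Let $u_n$ be maximal solutions in $\Omega$ with $\limsup E(u_n)\le E_c$. Suppose that the $X$-norms of $u_n$ before and after a time $s_n$ both tend to infinity (or are infinite). Then a subsequence of $u_n(s_n)$ converges in $\dot H^2$ modulo $\Gamma$.*

We pass to subsequences freely. By Lemma 3(c) with $\tilde u_n=0$, the norms $\|U(t)u_n(s_n)\|_{X(\mathbb R)}$ are bounded below. Also, for any function $v$,
$$\|v\|_X^2\le\|v\|_{L^\infty_tL_x^{p+2}}\|v\|_{L_t^{q/2}L_x^{\ell_1}}\lesssim\|v\|_{L^\infty_tL^{p+2}_x}\|v\|_S .$$
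After translating in time and applying elements of $\Gamma$, we may therefore assume
$$U(-s_n)u_n(s_n)=\phi+\psi_n,\qquad\phi\ne0,\qquad\psi_n\rightharpoonup0,\qquad s_n\to s_*\in[-\infty,\infty].$$
If $s_*$ is finite, another time translation lets us take $s_n=s_*=0$.

The kinetic energy decouples by weak convergence. The potential energy decouples by the Brezis–Lieb lemma [3] if $s_*=0$, and because $\|U(s_n)\phi\|_{p+2}\to0$ otherwise. Thus
$$E(u_n)=E(U(s_n)\phi)+E(U(s_n)\psi_n)+o(1).\tag{4.1}$$
In the focusing case $\limsup\|\Delta u_n(s_n)\|_2^2\le\frac d2E_c<\Sigma$. So for either sign (3.2) applies to both pieces, and both lie in $\Omega$ for large $n$.

Suppose that $\liminf\|\Delta\psi_n\|_2>0$. Let $v$ be the solution with datum $\phi$ if $s_*=0$, and with scattering state $\phi$ at $s_*$ otherwise. Let $w_n$ be the solution with $w_n(s_n)=U(s_n)\psi_n$. By (4.1) and (3.2), all these solutions have energy at most $E_c-c$ for some $c>0$. They are therefore global and uniformly bounded in $X(\mathbb R)$.

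We show that $w_n\to0$ almost everywhere. The sequence $w_n$ is bounded in $L^\infty_t\dot H^2$, and $\partial_tw_n$ is bounded in $L_t^\infty\dot H^{-2}$. By the Rellich and Arzelà–Ascoli theorems, a subsequence converges almost everywhere to some $w\in X$. Let $J_n$ be $\mathbb R$, $(s_n,\infty)$ or $(-\infty,s_n)$ according as $s_*$ is $0$, $-\infty$ or $+\infty$. On $J_n$,
$$w_n=U(t)\psi_n+D_{s_*}\big(1_{J_n}F(w_n)\big).$$
Now $U(t)\psi_n\rightharpoonup0$ in $X$ and $1_{J_n}F(w_n)\rightharpoonup F(w)$ in $Y$. Hence $w=D_{s_*}F(w)$. Applying Lemma 3(a) on successive intervals of small $X$-norm, starting from $s_*$, gives $w=0$.

Next,
$$|F(v+w_n)-F(v)-F(w_n)|\lesssim|v||w_n|^p+|v|^p|w_n| .$$
On the set $\{|w_n|\le|v|/\varepsilon\}$, the right side tends to $0$ in $Y$ by dominated convergence. Elsewhere it is at most $(\varepsilon+\varepsilon^p)|w_n|^{p+1}$. So it tends to $0$ in $Y$. Since also $v(s_n)-U(s_n)\phi\to0$ in $\dot H^2$, Lemma 3(c) applies to $\tilde u_n=v+w_n$. It bounds $u_n$ in $X(\mathbb R)$, a contradiction.

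Hence $\psi_n\to0$ strongly along a subsequence. If $s_*=+\infty$, then $\|U(t)(\phi+\psi_n)\|_{X([s_n,\infty))}\to0$, and Lemma 3(c) contradicts the hypothesis. The case $s_*=-\infty$ is symmetric. So $s_n=0$ and $u_n(0)\to\phi$. This proves the claim.

By the definition of $E_c$, there is a sequence satisfying the hypotheses of the claim with $s_n=0$. Let $u:I\to\Omega$ be the maximal solution with the limiting datum. By Lemma 3(b,c), its $X$-norm is infinite in both time directions. In particular $E(u)=E_c$.

The claim now applies to $u$ at any sequence of times $t_n\in I$. Along a subsequence, $h_nu(t_n)$ converges to a nonzero limit for some $h_n\in\Gamma$. Consequently
$$\inf_{t\in I}\ \sup_{g\in\Gamma}\|gu(t)\|_{L^2(B_1)}=:2c>0.$$
Choose $g(t)$ with $\|g(t)^{-1}u(t)\|_{L^2(B_1)}>c$. By continuity of $u$, we can take $g(t)$ piecewise constant.

With $t_n$ and $h_n$ as above, the sequence $g(t_n)^{-1}h_n^{-1}$ stays in a compact subset of $\Gamma$. Otherwise a subsequence of $g(t_n)^{-1}u(t_n)$ would tend weakly to $0$, and hence to $0$ in $L^2(B_1)$. So the closure $\mathcal K$ of $\{g(t)^{-1}u(t)\}$ is compact. It lies in $\{f\in\Omega:E(f)=E_c\}$. ∎

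Theorem 1 follows from Lemma 4, Proposition 5 and Theorem 2. The rest of the paper proves Theorem 2.

## 5. A Morawetz identity modulo affine functions

Let $\kappa=\frac1{p+2}<\frac12$.

**Lemma 6.** *Let $R\ge1$, $B=B_R$ and $b\in C_c^\infty(B;\mathbb R^d)$. Let $u$ be a solution on $[t_1,t_2]$ with $\sup_t\|\Delta u(t)\|_2\le M$. Put $\mathsf e(t)=\int_Be[u(t)]\,dx$. Then*
$$Z(t_2)-Z(t_1)=-4\int_{t_1}^{t_2}\!\!\int\nabla b:T[u]\,dx\,dt+\int_{t_1}^{t_2}\mathcal R(t)\,dt,$$
*where $|Z(t)|\le C\mathsf e(t)$ and, for every measurable set $Q\subset\mathbb R^d$,*
$$|\mathcal R(t)|\le C|Q\cap B|^{1/d}\,\mathsf e(t)+C\,\mathsf e(t)^{1-\kappa}\Big(\int_{B\setminus Q}e[u(t)]\,dx\Big)^{\kappa}.\tag{5.1}$$
*The constant $C$ depends only on $d$, $R$, $b$ and $M$.*

*Proof.* Fix an even function $\varphi\in C_c^\infty(B_1;\mathbb R)$ with $\int\varphi=1$. For a distribution $f$, define the affine function
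$$Pf(x)=\langle f,\varphi\rangle-x\cdot\langle f,\nabla\varphi\rangle .$$
Let $w=u-Pu$. Then $\nabla^2w=\nabla^2u$, $\int\varphi w=0$ and $\int\varphi\nabla w=0$. By the Sobolev–Poincaré inequality,
$$\|w\|_{H^1(B)}\lesssim\|\nabla^2u\|_{L^{2d/(d+2)}(B)}.\tag{5.2}$$

Let $\mathcal A=b\cdot\nabla+\frac12\operatorname{div}b$, which is skew-adjoint, and set
$$Z=\operatorname{Im}\int\bar w\,\mathcal Aw\,dx.$$
By (5.2), $|Z|\lesssim\mathsf e$. We have $\partial_tw=iH$ with
$$H=\Delta^2w+F(u)-P\big(\Delta^2u+F(u)\big).$$
Thus $Z'=-2\operatorname{Re}\int\bar H\mathcal Aw$. Since $\operatorname{Re}\int\Delta\bar w\,\mathcal A\Delta w=0$,
$$
-\tfrac12Z'=\operatorname{Re}\int\Big(\Delta\bar w\,[\Delta,\mathcal A]w+\overline{F(u)}\,\mathcal Au-\overline{F(u)}\,\mathcal APu-\overline{P(\Delta^2u+F(u))}\,\mathcal Aw\Big)dx.\tag{5.3}
$$
To justify (5.3), mollify $u$ and $F(u)$ in space, integrate in time, and pass to the limit. Every term converges, because $u\in C_tH^2_{\rm loc}$ and $F(u)\in L^2_{t,x}$.

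Direct computation gives
$$[\Delta,\mathcal A]w=2\sum_{k,l}\partial_kb_l\,\partial_k\partial_lw+(\Delta b+\nabla\operatorname{div}b)\cdot\nabla w+\tfrac12(\Delta\operatorname{div}b)\,w .$$
For almost every $t$ we have $F(u(t))\in L^2$, and then the chain rule gives
$$\operatorname{Re}\int\overline{F(u)}\,\mathcal Au=\mu\Big(\frac12-\frac1{p+2}\Big)\int|u|^{p+2}\operatorname{div}b=\frac{2\mu}d\int|u|^{p+2}\operatorname{div}b .$$
This term and the second-order part of the commutator together contribute $2\int\nabla b:T[u]$ to (5.3). The remaining terms define $-\frac12\mathcal R$.

On $B$ we have $|Pf|\lesssim\|f\|_{L^1(B)}$ and $|P\Delta^2u|\lesssim\|\Delta u\|_{L^2(B)}$. Also $\|F(u)\|_{L^1(B)}\lesssim\mathsf e^{1-\kappa}\lesssim\mathsf e^{1/2}$, since $\mathsf e\le C(M)$. Hence
$$|\mathcal R|\lesssim\mathsf e^{1/2}\|w\|_{H^1(B)}+\mathsf e^{1-\kappa}\|u\|_{L^1(B)}.$$
Put $\theta=|Q\cap B|^{1/d}$ and $\mathsf e_1=\int_{B\setminus Q}e[u]\le\mathsf e$. Split $B$ into $B\cap Q$ and $B\setminus Q$. Hölder's inequality and (5.2) give
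$$\|w\|_{H^1(B)}\lesssim\theta\,\mathsf e^{1/2}+\mathsf e_1^{1/2},\qquad\|u\|_{L^1(B)}\lesssim\theta\,\mathsf e^\kappa+\mathsf e_1^\kappa .$$
Since $\mathsf e^{1/2}\mathsf e_1^{1/2}\le\mathsf e^{1-\kappa}\mathsf e_1^\kappa$, estimate (5.1) follows. ∎

## 6. Proof of Theorem 2

Let $\mathcal K$ be as in Theorem 2, and suppose that $u$ is a $\mathcal K$-solution with lifespan $I$. Constants may now depend on $\mathcal K$.

The hypothesis implies $0\notin\mathcal K$. After a fixed dilation of $\mathcal K$, we may assume that $\int_{B_1}|f|^2\ge c_*>0$ for all $f\in\mathcal K$. By compactness there is also $c_1>0$ such that
$$\int\big(\Pi:T[f]-c_1e[f]\big)dx\ge c_1\qquad\text{for all }f\in\mathcal K\text{ and all }\Pi.\tag{6.1}$$
The function $\lambda$ is bounded on compact subintervals of $I$, because $u$ is continuous and no sequence in $\mathcal K$ tends weakly to $0$.

### 6.1. Local mass and concentration

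Define
$$\omega(\theta)=\sup\big\{\|g_{y,\lambda}f\|_{H^1(B_2)}:\ f\in\mathcal K,\ y\in\mathbb R^d,\ 0<\lambda\le\theta\big\}.$$
This function is bounded and nondecreasing. By weak convergence and Rellich's theorem, $\omega(\theta)\to0$ as $\theta\to0$.

Fix $\chi\in C_c^\infty(B_2)$ with $0\le\chi\le1$ and $\chi=1$ on $B_1$. Put
$$M_{y,R}(t)=\int\chi\Big(\frac{x-y}R\Big)|u(t,x)|^2dx.$$
The equation gives
$$M_{0,1}'=-2\operatorname{Im}\int(2\nabla\chi\cdot\nabla\bar u+\bar u\Delta\chi)\,\Delta u\,dx .$$
By scaling and translation,
$$M_{y,R}(t)\le R^4\omega\big(\lambda(t)/R\big)^2,\qquad|M_{y,R}'(t)|\le C\omega\big(\lambda(t)/R\big),\tag{6.2}$$
$$M_{x(t),R}(t)\ge c_*\lambda(t)^4\qquad\text{for }R\ge\lambda(t).\tag{6.3}$$

Thus $M_{x(t),\lambda(t)}(s)\ge\frac12c_*\lambda(t)^4$ whenever $s\in I$ and $|s-t|\le c\lambda(t)^4$. For these $s$, Hölder's inequality gives
$$\int_{B(x(t),2\lambda(t))}|u(s)|^{p+2}dx\gtrsim1.$$
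We obtain the analogue of the potential energy concentration in [16]. There is $c_0=c_0(\mathcal K)>0$ such that, for every interval $J\subset I$ and every $t\in J$ with $|J|\ge\lambda(t)^4$,
$$\int_J\int_{B(x(t),2\lambda(t))}e[u(s)]\,dx\,ds\ge c_0\lambda(t)^4.\tag{6.4}$$

### 6.2. The main estimate

**Proposition 7.** *There is $L<\infty$ such that $|J|\le L\sup_J\lambda^4$ for every compact interval $J\subset I$.*

*Proof.* Suppose not. Rescaling and translating time, we obtain for each integer $j\ge4$ a $\mathcal K$-solution $u_j$ such that
$$\lambda(t)\le1\ \text{ on }[0,L_j],\qquad L_j\ge2^{45j}.$$
In Steps 1 and 2 we fix a large $j$ and mostly omit it from the notation. All constants are independent of $j$.

Define the *core* at time $t$ by $Q(t)=B(x(t),j\lambda(t))$. Let
$$\varepsilon_j=\frac1j+\sup_{f\in\mathcal K}\int_{|x|\ge j}e[f]\,dx,$$
so that $\varepsilon_j\to0$. Define the following functions in $L^1(\mathbb R^d)$:
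$$
\rho=\int_0^{L_j}e[u_j(t)]\,dt,\qquad A=\int_0^{L_j}T[u_j(t)]\,dt,
$$
$$
\sigma=\int_0^{L_j}1_{\mathbb R^d\setminus Q(t)}\,e[u_j(t)]\,dt,\qquad h=e[u_j(0)]+e[u_j(L_j)].
$$
They satisfy
$$|A|\le C\rho,\qquad cL_j\le\rho(\mathbb R^d)\le CL_j,\qquad\sigma(\mathbb R^d)\le\varepsilon_jL_j,\qquad h(\mathbb R^d)\le C.\tag{6.5}$$

**Step 1. Choice of the centre.** Let $G_s$ be the heat kernel. Put
$$\rho_s=G_s*\rho>0,\qquad a_s=(G_s*A)/\rho_s .$$
Then $|a_s|\le C$. Since $\rho_s$ and $\rho_sa_s$ solve the heat equation,
$$(\partial_s-\Delta)\big(\rho_s|a_s|^2\big)=-2\rho_s|\nabla a_s|^2 .$$
Integrate this against $\chi(x/R)$ over $s_0<s<s_1$. Let $R\to\infty$, and then let $s_0\to0$ and $s_1\to\infty$. This gives
$$\int_0^\infty\!\!\int\rho_s|\nabla a_s|^2\,dx\,ds\le CL_j.$$
By Fubini's theorem, this is the same as
$$\int\Big(\int_0^\infty\big(G_s*|\nabla a_s|^2\big)(x)\,ds\Big)\rho(x)\,dx\le CL_j.\tag{6.6}$$

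We also use the Besicovitch maximal inequality [12, Theorem 2.19]. For finite positive Borel measures $\rho$ and $\tau$ on $\mathbb R^d$, and $\alpha>0$,
$$\rho\Big(\Big\{x:\ \sup_{r>0}\frac{\tau(B(x,r))}{\rho(B(x,r))}>\alpha\Big\}\Big)\le\frac{C_d\,\tau(\mathbb R^d)}\alpha.\tag{6.7}$$
It requires no doubling condition on $\rho$.

We claim that, for a fixed large $C_1$ and all large $j$, some point $x_0$ has the following properties.

(i) $x_0\in Q(t)$ for some $t\in[0,L_j]$.

(ii) For all $r>0$,
$$\sigma(B(x_0,r))\le C_1\varepsilon_j\,\rho(B(x_0,r)),\qquad h(B(x_0,r))\le C_1L_j^{-1}\rho(B(x_0,r)).$$

(iii) $\int_0^\infty(G_s*|\nabla a_s|^2)(x_0)\,ds\le C_1$.

Indeed, $\rho=\sigma$ outside the open set $\bigcup_tQ(t)$. So (i) fails on a set of $\rho$-measure at most $\varepsilon_jL_j$. By (6.5)–(6.7), properties (ii) and (iii) fail on a set of $\rho$-measure at most $CL_j/C_1$. Since $\rho(\mathbb R^d)\ge cL_j$, the claim follows.

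**Step 2. Choice of the radius.** Let
$$\beta=\tfrac92,\qquad m(r)=r^{-\beta}\rho(B(x_0,r)).$$
The function $m$ is continuous on $(0,\infty)$ and tends to $0$ at infinity. Take $t$ as in (i). Then $B(x(t),2\lambda(t))\subset B(x_0,2j\lambda(t))$. By (6.4) and $\lambda(t)\le1$,
$$m(2j\lambda(t))\ge c_0\lambda(t)^{4-\beta}(2j)^{-\beta}\ge c_0j^{-2\beta}.$$

For $1\le k\le j$, put $\delta_k=c_0(2^kj^2)^{-\beta}$. Let $r_k$ be the largest radius with $m(r_k)=\delta_k$. Then $m\le\delta_k$ on $[r_k,\infty)$.

For $k<j$ we have $m(2r_k)\ge2^{-\beta}\delta_k=\delta_{k+1}$, and therefore $r_{k+1}\ge2r_k$. So the $j$ intervals $(r_k^2,4r_k^2)$ are disjoint. By (iii), one of the radii $r=r_k$ satisfies
$$\int_{r^2}^{4r^2}\big(G_s*|\nabla a_s|^2\big)(x_0)\,ds\le C_1/j.\tag{6.8}$$

This radius has three further properties. First, by construction,
$$\rho(B(x_0,Rr))\le R^\beta\rho(B(x_0,r))\qquad\text{for all }R\ge1.\tag{6.9}$$

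Second, $\delta_jr^\beta\le CL_j$. Since $4/\beta=8/9$,
$$r^4/L_j\le C(2^jj^2)^4L_j^{-1/9}\le Cj^82^{-j}.\tag{6.10}$$

Third, the nearby cores are small. For $R\ge1$ and $t\in[0,L_j]$,
$$Q(t)\cap B(x_0,Rr)\ne\emptyset\quad\Longrightarrow\quad j\lambda(t)\le2Rr/j.\tag{6.11}$$
To see this, write $\lambda=\lambda(t)$. We have $B(x(t),2\lambda)\subset B(x_0,Rr+2j\lambda)$. So (6.4) gives
$$c_0\lambda^\beta\le c_0\lambda^4\le\delta_k(Rr+2j\lambda)^\beta\le c_0j^{-2\beta}(Rr+2j\lambda)^\beta .$$
Hence $(j-2)j\lambda\le Rr$, which implies (6.11).

**Step 3. Passage to a limit.** Rescale by
$$v_j(t,y)=r^{\frac{d-4}2}u_j(r^4t,x_0+ry),\qquad t\in J_j=[0,L_j/r^4].$$
The rescaled cores are $Q_j(t)=r^{-1}(Q(r^4t)-x_0)$. With $\gamma_j=r^4/\rho(B(x_0,r))$, define
$$\nu_j=\gamma_j\int_{J_j}e[v_j]\,dt,\qquad\mathsf A_j=\gamma_j\int_{J_j}T[v_j]\,dt,$$
$$\sigma_j=\gamma_j\int_{J_j}1_{\mathbb R^d\setminus Q_j(t)}\,e[v_j]\,dt,\qquad h_j=\gamma_j\big(e[v_j(0)]+e[v_j(L_j/r^4)]\big).$$
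Then $\nu_j(B_R)=\rho(B(x_0,Rr))/\rho(B(x_0,r))$. By (ii), (6.9) and (6.10), for each $R\ge1$,
$$\nu_j(B_1)=1,\qquad\nu_j(B_R)\le R^\beta,\qquad|\mathsf A_j|\le C\nu_j,$$
$$\sigma_j(B_R)\le C_1\varepsilon_jR^\beta\to0,\qquad h_j(B_R)\le C_1\frac{r^4}{L_j}R^\beta\to0 .$$
By (6.11), any core $Q_j(t)$ that meets $B_R$ has radius at most $2R/j$, and so lies in $B_{2R}$.

Along a subsequence, $\nu_j\to\nu$ and $\mathsf A_j\to\mathsf A$ as Radon measures, tested against $C_c(\mathbb R^d)$. The limit $\mathsf A$ takes values in symmetric matrices, $|\mathsf A|\le C\nu$, and
$$\nu(\overline{B_1})\ge1,\qquad\nu(B_R)\le R^\beta\quad\text{for }R\ge1.\tag{6.12}$$

**Step 4. The limit is divergence-free.** Let $R\ge1$ and $b\in C_c^\infty(B_R;\mathbb R^d)$. Apply Lemma 6 to $v_j$ on $J_j$, taking $Q=Q_j(t)$ at time $t$. Multiply by $\gamma_j$ and use Hölder's inequality in time. This gives
$$\Big|\int\nabla b:\mathsf A_j\,dy\Big|\le C_{b,R}\Big(h_j(B_R)+j^{-1}\nu_j(B_R)+\nu_j(B_R)^{1-\kappa}\sigma_j(B_R)^\kappa\Big)\to0 .$$
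Therefore
$$\operatorname{div}\mathsf A=0.\tag{6.13}$$

**Step 5. The limit inherits positivity.** Fix $\Pi$, $R\ge1$ and $0\le\psi\in C_c^\infty(B_R)$. For $t\in J_j$ put
$$\Phi=\Pi:T[v_j(t)]-c_1e[v_j(t)],$$
so that $|\Phi|\le Ce[v_j(t)]$. By (6.1) and scale invariance, for large $j$ and all $t$,
$$\int_{Q_j(t)}\Phi\,dy\ge c_1-C\varepsilon_j\ge0 .$$
If $Q_j(t)$ meets $B_R$, then on $Q_j(t)$ the function $\psi$ differs from a nonnegative constant by $O(1/j)$. If it does not, then $\psi$ vanishes on $Q_j(t)$. In both cases,
$$\int\psi\Phi\,dy\ge-\frac{C_{\psi,R}}j\int_{B_{2R}}e[v_j(t)]\,dy-C_{\psi,R}\int_{B_R\setminus Q_j(t)}e[v_j(t)]\,dy .$$
Multiply by $\gamma_j$, integrate over $J_j$, and let $j\to\infty$. We obtain the inequality of measures
$$\Pi:\mathsf A\ge c_1\nu\qquad\text{for every }\Pi.\tag{6.14}$$

**Step 6. The limit has constant direction.** After rescaling, (6.8) reads
$$\int_1^4\!\int G_s(y)\,\Big|\nabla\Big(\frac{G_s*\mathsf A_j}{G_s*\nu_j}\Big)(y)\Big|^2dy\,ds\le\frac{C_1}j .$$
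The measures $\nu_j$ and $\mathsf A_j$ have uniform polynomial growth. So $G_s*\nu_j$, $G_s*\mathsf A_j$ and their gradients converge pointwise to the corresponding quantities for $\nu$ and $\mathsf A$. Moreover $G_s*\nu>0$ everywhere, by (6.12).

By Fatou's lemma, the same integral vanishes for $\nu$ and $\mathsf A$. Hence there are $s\in(1,4)$ and a constant symmetric matrix $a$ such that
$$G_s*\mathsf A=a\,\vartheta,\qquad\text{where }\vartheta:=G_s*\nu>0 .$$

**Step 7. Contradiction.** Convolving (6.14) with $G_s$ gives $\Pi:a\ge c_1>0$ for every $\Pi$. So $\ker a$ contains no subspace of dimension $d-4$. Equivalently, $\operatorname{rank}a\ge5$.

Convolving (6.13) with $G_s$ gives $a\nabla\vartheta=0$. Thus the positive smooth function $\vartheta$ is invariant under translations in $(\ker a)^\perp$, a subspace of dimension at least five. It follows that
$$\int_{B_R}\vartheta\,dy\ge cR^5\qquad\text{for large }R.$$
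On the other hand, (6.12) gives, for $R\ge1$,
$$\int_{B_R}\vartheta\,dy\le\int G_s(z)\,\nu(B_{R+|z|})\,dz\le CR^{9/2}.$$
These two bounds are incompatible as $R\to\infty$. ∎

### 6.3. Conclusion

Let $J\subset I$ be a compact interval, and rescale so that $\sup_J\lambda=1$. By Proposition 7, $|J|\le L$. Choose $t_1\in J$ with $\lambda(t_1)\ge\frac12$. For any $t_2\in J$ and $R\ge1$, (6.2) and (6.3) give
$$\frac{c_*}{16}\le M_{x(t_1),R}(t_1)\le R^4\omega\big(\lambda(t_2)/R\big)^2+CL\,\omega(1/R).$$
Fix $R$, independently of $J$, so that the last term is at most $c_*/32$. Since $\omega(\theta)\to0$ as $\theta\to0$, we get $\lambda(t_2)\ge\eta$ for some $\eta>0$ independent of $J$.

Undoing the scaling, $\inf_J\lambda\ge\eta\sup_J\lambda$ for every compact interval $J\subset I$. So $\lambda$ is bounded above and below by positive constants on all of $I$. By Proposition 7, $I$ is bounded.

However, $\|U(t)f\|_{X([-\tau,\tau])}\to0$ as $\tau\to0$, uniformly for $f\in\mathcal K$. By Lemma 3(c), all data in $\mathcal K$ therefore have a common existence time $\tau_0>0$. Hence $t+\tau_0\lambda(t)^4\in I$ for every $t\in I$. Since $\lambda$ is bounded below, $\sup I=\infty$.

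This contradiction proves Theorem 2, and with it Theorem 1. ∎

## References

1. L. Ambrosio, H. M. Soner, *A measure theoretic approach to higher codimension mean curvature flows*, Ann. Scuola Norm. Sup. Pisa 25 (1997).
2. M. Ben-Artzi, H. Koch, J.-C. Saut, *Dispersion estimates for fourth order Schrödinger equations*, C. R. Acad. Sci. Paris 330 (2000).
3. H. Brezis, E. Lieb, *A relation between pointwise convergence of functions and convergence of functionals*, Proc. Amer. Math. Soc. 88 (1983).
4. G. De Philippis, F. Rindler, *On the structure of $\mathcal A$-free measures and applications*, Ann. of Math. 184 (2016).
5. B. Dodson, *Global well-posedness and scattering for the focusing, cubic Schrödinger equation in dimension $d=4$*, Ann. Sci. Éc. Norm. Supér. 52 (2019).
6. L. Gennaioli, F. Rindler, *Concentration phenomena and the Vanishing Mass Conjecture*, arXiv:2608.20899.
7. P. Gérard, *Description du défaut de compacité de l'injection de Sobolev*, ESAIM Control Optim. Calc. Var. 3 (1998).
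8. T. Inui, K. Komada, K. Nishimura, *Scattering of non-radial solutions for the fourth-order Schrödinger equation with $\dot H^{1/2}$-critical and supercritical nonlinearity*, arXiv:2610.05802.
9. C. Kenig, F. Merle, *Global well-posedness, scattering and blow-up for the energy-critical, focusing, non-linear Schrödinger equation in the radial case*, Invent. Math. 166 (2006).
10. R. Killip, M. Visan, *The focusing energy-critical nonlinear Schrödinger equation in dimensions five and higher*, Amer. J. Math. 132 (2010).
11. E. Lieb, *Sharp constants in the Hardy–Littlewood–Sobolev and related inequalities*, Ann. of Math. 118 (1983).
12. P. Mattila, *Geometry of Sets and Measures in Euclidean Spaces*, Cambridge University Press, 1995.
13. V. Maz'ya, *Sobolev Spaces*, 2nd ed., Springer, 2011 (for the Sobolev–Poincaré and Rellich theorems).
14. C. Miao, G. Xu, L. Zhao, *Global well-posedness and scattering for the focusing energy-critical nonlinear Schrödinger equations of fourth order in the radial case*, J. Differential Equations 246 (2009); arXiv:0807.0690.
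15. C. Miao, G. Xu, L. Zhao, *Global well-posedness and scattering for the defocusing energy-critical nonlinear Schrödinger equations of fourth order in dimensions $d\ge9$*, J. Differential Equations 251 (2011); arXiv:0807.0692.
16. C. Miao, J. Zhang, J. Zheng, *The defocusing energy-critical wave equation with a cubic convolution*, arXiv:1209.3096.
17. B. Pausader, *Global well-posedness for energy critical fourth-order Schrödinger equations in the radial case*, Dyn. Partial Differ. Equ. 4 (2007), 197–225.
18. B. Pausader, *The cubic fourth-order Schrödinger equation*, J. Funct. Anal. 256 (2009); arXiv:0807.4916.
19. B. Pausader, *The focusing energy-critical fourth-order Schrödinger equation with radial data*, Discrete Contin. Dyn. Syst. 24 (2009), 1275–1292.
20. B. Pausader, *Scattering for the beam equation in low dimensions*, Indiana Univ. Math. J. 59 (2010); arXiv:0903.3777.
21. D. Serre, *Divergence-free positive symmetric tensors and fluid dynamics*, Ann. Inst. H. Poincaré Anal. Non Linéaire 35 (2018).
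22. Q. Su, Z. Zhao, *Scattering below the ground state for the three-dimensional focusing energy-critical NLS*, arXiv:2609.30228.
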